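\documentclass[prl,twocolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ht}{\widetilde{H}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title{An Alternate Hamiltonian Without Spurious Local Minima\\ for the Sherrington-Kirkpatrick Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hamiltonian alternation frees an optimizer from the local minima of a cost function by switching to a second cost function, which has poor local minima of its own.
We show that for the Sherrington-Kirkpatrick spin glass the second function can be chosen to have none.
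It is the original Hamiltonian, evaluated on real-valued spins, plus a smooth symmetric term that does not depend on the couplings.
With high probability, every approximate local minimum of this function rounds to a spin configuration whose energy per spin is within any prescribed $\varepsilon$ of the ground state.
One round of alternation therefore suffices, from every initial configuration and in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

A local optimizer applied to a non-convex cost function returns a local minimum, and the quality of that minimum usually depends on where the search began.
Multi-start methods try many initial points, and simulated annealing~\cite{KGV} permits uphill moves.
Apte, Marwaha, and Murugan~\cite{AMM} proposed \emph{Hamiltonian alternation}, which minimizes a cost function $H$ and an alternate Hamiltonian $K(H)$ in turn.
The scalar function $K$ turns the high-lying minima of $H$ into maxima.
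They observed an advantage over multi-start for the Sherrington-Kirkpatrick (SK) model with $1000$ spins, but gave no bound on the number of rounds needed to reach a given energy.

Can the alternate Hamiltonian be chosen so that \emph{all} of its local minima are good?
This is the aim of non-oblivious local search in combinatorial optimization~\cite{KMSV}, and of the study of benign landscapes in machine learning~\cite{GHJY}.
The SK model~\cite{SK} is a demanding test. Its Hamiltonian is
\begin{equation}\label{eq:H}
H(x)=-\tfrac12\,x^{T}Ax,\qquad A=J/\sqrt N,
\end{equation}
where $J$ is symmetric, with zero diagonal and independent standard Gaussian entries above it.
The minimum of $H/N$ over $\{\pm1\}^N$ converges to $-P_*$, where $P_*\approx0.7632$ is the Parisi value~\cite{Parisi}.
The landscape has exponentially many local minima~\cite{TE}.
Simulations suggest that some local searches nevertheless approach $-P_*$ from a random start, but this is unproved~\cite{EBKZ,LK}.

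Earlier rigorous results are of two kinds.
The first concerns all local minima.
If spins are relaxed to unit vectors in $\R^k$, every local minimum is within $O(1/k)$ per spin of the semidefinite optimum~\cite{MMMO}.
For the SK model, however, that optimum is asymptotically just the spectral bound~\cite{MS}, and spectral rounding yields only $-2/\pi\approx-0.637$~\cite{ALR}.

The second kind reaches $-P_*$ along one prescribed trajectory.
Following Subag's algorithm for spherical models~\cite{Subag}, Montanari's message-passing algorithm~\cite{Montanari,AMS} moves from the center of the cube to a corner while each coordinate imitates a martingale.
Its hypothesis on the Parisi measure has now been proved by Lopatto~\cite{Lopatto}, and Herman \emph{et al.}~\cite{Herman} give a version that costs $O(N^2/\varepsilon)$ operations.
Closest to our work is the potential Hessian ascent of Jekel, Sandhu, and Shi~\cite{JSS}.
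They add to $H$ a disorder-independent potential related to the generalized Thouless-Anderson-Palmer correction~\cite{CPS}, and take specially distributed random steps from the origin.
These results do not control the local minima that lie away from the trajectory.

Here we obtain both properties at once.
Call $x\in\R^N$ a \emph{$\zeta$-minimum} of a smooth function $F$ if
\begin{equation}\label{eq:zmin}
\|\nabla F(x)\|\le\zeta\sqrt N,\qquad \nabla^2F(x)\succeq-\zeta I .
\end{equation}
Every local minimum is a $\zeta$-minimum. We apply $\sign$ coordinatewise, with $\sign0=1$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there are constants $\zeta,c>0$ and smooth permutation-invariant functions $R:\R^N\to\R$, independent of $J$, with the following property.
For large $N$, with probability at least $1-e^{-cN}$, every $\zeta$-minimum $x$ of
\begin{equation}\label{eq:Ht}
\Ht(x)=H(x)+NR(x)
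\end{equation}
satisfies $H(\sign x)\le-(P_*-\varepsilon)N$.
Moreover, from every point of $[-1,1]^N$, a $\zeta$-minimum is reached in $O(N)$ descent steps, each of polynomial cost.
\end{theorem}

The value $P_*$ is the best possible.
To our knowledge, no disorder-independent modification of $H$ was known whose local minima all improve on $2/\pi$.

We begin with a deterministic construction for quadratic Hamiltonians that satisfy a spectral condition.
Its input is a one-dimensional diffusion, and an elementary example already gives $0.7627$ in place of $P_*$.
After collecting the parameters and counting descent steps, we verify the spectral condition for the SK model and raise the constant to $P_*$.

\section{Theory of the Alternate Hamiltonian}

No function of the energy alone can do what Theorem~\ref{thm:main} asks.
Let $H$ be continuous on a compact connected domain, let $x_0$ be a local minimum of $H$, and let $K$ be continuous.
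Let $e$ minimize $K$ on $[H(x_0),\max H]$.
If $e=H(x_0)$, then $x_0$ is a local minimum of $K(H)$.
Otherwise every point with $H=e$ is one, and such points exist.
Either way, $K(H)$ has a local minimum with energy at least $H(x_0)$.
We therefore let the alternate Hamiltonian depend also on the empirical distribution of the coordinates.

Write $\av{f(x)}=N^{-1}\sum_if(x_i)$, with products of vectors taken coordinatewise.
The symbols $\|\cdot\|$ and $\|\cdot\|_F$ denote the Euclidean (or operator) norm and the Frobenius norm.
Constants never depend on $N$ or $A$.

We call a symmetric matrix $A$ \emph{$L$-generic} if $\|A\|\le3$ and the following holds.
For all $d\in[-L,L]^N$, $s\in[0,L]^N$, and symmetric $X$ with $\|X\|_F\le L$, the relation $\diag(d)+X\succeq A$ implies
\begin{equation}\label{eq:generic}
\av{ds^2}\ge2\av{s}\sqrt{\av{s^2}}-1/L .
\end{equation}
This bounds from below the on-site curvature $d$ that is needed to make a point stable.

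A \emph{spreading rule} is a continuous function $s\ge0$ on $[0,\tau_*]\times[-1,1]$ such that $s(\tau,\pm1)=0$ and $s(\tau,z)^2$ is Lipschitz in $z$, uniformly in $\tau$.
It defines a martingale in $[-1,1]$ by
\begin{equation}
dM_\tau=s(\tau,M_\tau)\,dB_\tau,\qquad M_0=0,
\end{equation}
where $B$ is a Brownian motion.
The solution is unique because $s$ is H\"older-$\frac12$ in $z$~\cite{SDE}.
The \emph{variance} of the rule is $\E M_{\tau_*}^2$, and its \emph{value} is
\begin{equation}\label{eq:value}
\int_0^{\tau_*}\E s(\tau,M_\tau)\,\sqrt{\E s(\tau,M_\tau)^2}\;d\tau .
\end{equation}
Up to a change of time, this is the objective of the control problem in Ref.~\cite{AMS}.
A number $\mathcal E$ is \emph{attainable} if for every $\alpha>0$ some rule has variance above $1-\alpha$ and value above $\mathcal E-\alpha$.

\begin{theorem}\label{thm:det}
Let $\mathcal E$ be attainable and let $\varepsilon>0$.
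There are $\zeta,L>0$ and smooth permutation-invariant functions $R$ such that, for every $L$-generic $A$, every $\zeta$-minimum $x$ of $\Ht=H+NR$ satisfies $H(\sign x)\le-(\mathcal E-\varepsilon)N$.
\end{theorem}

The construction has two parts.
We first build a function $D$ that forecasts the excess energy left after the coordinates have spread to $\pm1$.
Its Hessian has an unstable direction until the spreading is complete.
We then arrange that a point with a poor forecast slides toward the origin, and from there to a point with a good forecast.

\subsection{Forecasting the final energy}

Set $\alpha=\min\{1/5,(\varepsilon/18)^2\}$.

\begin{lemma}\label{lem:smooth}
There is a rule on $[0,T]$, with $1-\alpha<T\le1$ and value above $\mathcal E-\alpha$, such that $\E s(t,M_t)^2=1$ for all $t$.
Extended by zero, $s$ is smooth on $[0,T]\times\R$ and is positive exactly for $|z|<1$.
\end{lemma}

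\begin{proof}
Take a rule with variance above $1-\alpha$ and value above $\mathcal E-\alpha$.
Approximate it uniformly by smooth functions that are positive exactly for $|z|<1$, for instance positive polynomials times cutoffs.
The corresponding martingales are tight, and every limit point solves the original equation.
By uniqueness they converge in law, so their variances and values converge.
Fix a close approximation and use $t=\E M_\tau^2$ as the time.
This change is smooth, with $dt/d\tau=\E s^2>0$.
It replaces $s$ by $s/\sqrt{\E s^2}$ and preserves Eq.~\ref{eq:value}.
\end{proof}

For this rule and $0\le t\le\tau\le T$, define
\begin{align}
v(t,z)&=\E\Big[\int_t^Ts(\tau,M_\tau)\,d\tau\;\Big|\;M_t=z\Big],\\
\psi_\tau(t,z)&=\E\big[s(\tau,M_\tau)^2\,\big|\,M_t=z\big]-1 .
\end{align}
These functions are smooth~\cite{SDE} and constant for $|z|\ge1$, so their derivatives are bounded.
With primes denoting $z$-derivatives, they obey the backward equations
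\begin{equation}\label{eq:back}
\partial_tv+\tfrac12s^2v''=-s,\qquad
\partial_t\psi_\tau+\tfrac12s^2\psi_\tau''=0 .
\end{equation}
Lemma~\ref{lem:smooth} gives $v(0,0)>\mathcal E-\alpha$ and $\psi_\tau(0,0)=0$.
Also $\E[\int_t^Ts^2d\tau\,|\,M_t=z]\le1$, so the Cauchy-Schwarz inequality gives $0\le v(t,z)\le\sqrt{1-t}$.

For $m\in\R^N$ let
\begin{equation}
P(t,m)=\int_t^T\av{\psi_\tau(t,m)}^2\,d\tau .
\end{equation}
This penalizes coordinate distributions that would later violate the normalization $\E s^2=1$.
Choose a smooth $\chi:\R\to[0,1]$ that equals $1$ up to $1-\alpha$ and vanishes on a neighborhood of $[T,\infty)$.
Choose a smooth $b\ge0$ with
\begin{equation}\label{eq:b}
(z^2-1)_+-\alpha\le b(z)\le(z^2-1)_+
\end{equation}
and $b(z)=z^2-1$ for $|z|\ge2$.
For a constant $\kappa>0$ fixed below, put $\lambda(t)=(2\kappa/\alpha)e^{\kappa(1-t)}$ and
\begin{align}
g(t,m)={}&v(0,0)-\alpha(1+t)+\av{b(m)}/\alpha\nonumber\\
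&+\chi(t)\big[\lambda(t)P(t,m)-\av{v(t,m)}\big].\label{eq:g}
\end{align}
The role of time is played by $q=\av{m^2}$. We define
\begin{equation}
U(m)=g(q,m),\qquad D(m)=H(m)/N+U(m).
\end{equation}

\begin{lemma}\label{lem:unstable}
There are $\kappa,\zeta_1,L>0$ such that the following holds for every $L$-generic $A$.
If $\nabla^2(ND)(m)\succeq-\zeta_1I$ on the subspace orthogonal to $\one=(1,\dots,1)$, then $q>1-\alpha$.
\end{lemma}

\begin{proof}
Suppose that $q\le1-\alpha$. Evaluate everything at $t=q$, and put $s_i=s(q,m_i)$.
At least a fraction $\alpha/2$ of the coordinates satisfy $m_i^2\le1-\alpha/2$.
Hence $\av{s^2}\ge c_0$, where $c_0>0$ depends only on $\alpha$ and the rule.

Differentiating Eq.~\ref{eq:g} gives $\partial_i(NU)=2m_i\partial_tg+V'(m_i)$, where
\begin{equation*}
V(z)=\frac{b(z)}{\alpha}-v(t,z)+2\lambda\int_t^T\av{\psi_\tau}\,\psi_\tau(t,z)\,d\tau .
\end{equation*}
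A second differentiation gives
\begin{equation}
\nabla^2(NU)=\diag(d)+X,\quad d_i=2\partial_tg+V''(m_i).
\end{equation}
The matrix $X$ collects the terms in which the second derivative falls on $q$ or on an average.
Thus $|X_{ij}|\le C(1+|m_i|)(1+|m_j|)/N$, and both $\|X\|_F$ and $\max_i|d_i|$ are bounded.

Define
\begin{equation*}
\Delta=\av{s^2}-1,\qquad Y=2\int_t^T\av{\psi_\tau}\av{\partial_t\psi_\tau}\,d\tau .
\end{equation*}
Since $\av{\psi_t(t,m)}=\Delta$, we have $\partial_tP=Y-\Delta^2$.
Using Eq.~\ref{eq:back} and $b''s^2=0$, we find
\begin{align*}
\partial_tg&=-\alpha-\av{\partial_tv}+\lambda(Y-\Delta^2-\kappa P),\\
\tfrac12\av{V''s^2}&=\av{\partial_tv}+\av s-\lambda Y .
\end{align*}
Multiply the first line by $\av{s^2}=1+\Delta$ and add the second:
\begin{align}
\tfrac12\av{ds^2}={}&\av s-\alpha\av{s^2}-\Delta\av{\partial_tv}\nonumber\\
&+\lambda\big[\Delta Y-\av{s^2}(\Delta^2+\kappa P)\big].\label{eq:key}
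\end{align}
There is a constant $C_0$, depending only on the rule, with $\av s+|\av{\partial_tv}|\le C_0$ and $|Y|\le C_0\sqrt P$.
Take $\kappa=C_0^2/(2c_0^2)$.
Then $|\Delta Y|\le c_0\Delta^2/2+c_0\kappa P$, so the bracket in Eq.~\ref{eq:key} is at most $-c_0\Delta^2/2$.
Since $|1-\sqrt{1+\Delta}|\le|\Delta|$ and $\lambda\ge2\kappa/\alpha$,
\begin{align}
\av{ds^2}-2\av s\sqrt{\av{s^2}}
&\le-2\alpha c_0+2C_0|\Delta|-\lambda c_0\Delta^2\nonumber\\
&\le-2\alpha c_0+\frac{C_0^2}{\lambda c_0}\le-\alpha c_0.\label{eq:viol}
\end{align}

Let $Z=\diag(d)+\zeta_1I+X-A$ with $\zeta_1\le1$, and let $\Pi$ be the orthogonal projection onto $\one^\perp$.
By hypothesis $\Pi Z\Pi\succeq0$.
The matrix $\Pi Z\Pi-Z$ has rank at most two and bounded norm, so it can be absorbed into $X$.
For large $L$, Eq.~\ref{eq:generic} then shows that the left side of Eq.~\ref{eq:viol} is at least $-\zeta_1\av{s^2}-1/L$.
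This is a contradiction when $\zeta_1$ and $1/L$ are small.
\end{proof}

\begin{lemma}\label{lem:round}
If $\|A\|\le3$, $q>1-\alpha$, and $D(m)\le\alpha$, then $H(\sign m)\le-(\mathcal E-18\sqrt\alpha)N$.
\end{lemma}

\begin{proof}
For $q>1-\alpha$, the bound on $v$ gives
\begin{equation}\label{eq:Ulow}
U(m)\ge v(0,0)-\alpha(1+q)-\sqrt\alpha+\av b/\alpha .
\end{equation}
We also have $H(m)/N\ge-3q/2$, $v(0,0)\ge0$, and $q\le1+\alpha+\av b$.
Because $\alpha\le1/5$, the hypothesis $D\le\alpha$ forces $(1/\alpha-1.7)\av b\le2.9$, and so $\av b\le5\alpha$.
It follows that $\av{(m^2-1)_+}\le6\alpha$, that $q\le1+6\alpha$, and that
\begin{equation*}
\av{(|m|-1)^2}\le\av{|m^2-1|}\le2\cdot6\alpha+(1-q)\le13\alpha .
\end{equation*}
Returning to Eq.~\ref{eq:Ulow}, we get $H(m)/N\le\alpha-U\le-\mathcal E+4\sqrt\alpha$.
Replacing $m$ by $\sign m$ changes $H/N$ by at most $\frac32\sqrt{13\alpha}\,(1+\sqrt q)\le14\sqrt\alpha$.
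\end{proof}

\subsection{Removing the remaining minima}

The function $D$ may still have local minima with $q>1-\alpha$ and $D>\alpha$.
We remove them by making the overall scale of $x$ a free variable, as follows.

By Eqs.~\ref{eq:b} and~\ref{eq:g},
\begin{equation}\label{eq:coer}
U(m)\ge4\av{m^2}-2/\alpha\quad\text{for all }m .
\end{equation}
Also $U(0)=-\alpha$, and $|U(m)-U(0)|\le C\sqrt q$ for $q\le1$.
We can therefore fix $a>0$ with $52a^2\le\alpha$ such that
\begin{equation}\label{eq:small}
\av{m^2}\le9a^2\quad\Longrightarrow\quad U(m)\le-\alpha/2 .
\end{equation}
Put $h=13a^3$ and $\eta=\alpha a^2/8$.
We measure the scale of $x$ by $r=\av x/a$, and define
\begin{align}
G_0(x)&=3\av{x^2}-hr,\\
G_1(x)&=r^2\,U(x/r)+\eta\qquad(r>0).
\end{align}
Let $w=G_1-G_0$.
Let $\phi$ be smooth, with $\phi(z)=z$ for $z\le-1$, $\phi(z)=0$ for $z\ge1$, and $\phi''<0$ in between.
For $0<\gamma\le\eta/4$, set
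\begin{equation}\label{eq:R}
R(x)=r^4+G_0(x)+\gamma\,\phi\big(w(x)/\gamma\big),
\end{equation}
where the last term is taken to be zero for $r\le0$.
Thus $R-r^4$ is a smoothed minimum of $G_0$ and $G_1$.

Equation~\ref{eq:coer} gives $w\ge\eta-2r^2/\alpha$.
The last term of Eq.~\ref{eq:R} therefore vanishes for all $r\le r_0:=\sqrt{\alpha\eta}/2$, and $R$ is smooth on $\R^N$.
Note that $r_0\le a/2$.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $F_j=H+N(r^4+G_j)$ for $j=0,1$.
Let $\theta=\phi'(w/\gamma)\in[0,1]$, with $\theta=0$ for $r\le r_0$. Then
\begin{align}
\nabla\Ht={}&(1-\theta)\nabla F_0+\theta\nabla F_1,\label{eq:grad}\\
\nabla^2\Ht={}&(1-\theta)\nabla^2F_0+\theta\nabla^2F_1\nonumber\\
&+N\gamma^{-1}\phi''(w/\gamma)\,\nabla w\,\nabla w^T.\label{eq:hess}
\end{align}
Let $x$ be a $\zeta$-minimum of $\Ht$, with $\zeta\le1$.
The constants in this proof do not depend on $\gamma$ or $\zeta$.

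\emph{Step 1: $x$ is bounded.}
Both $H$ and $G_1-\eta$ are homogeneous of degree two. By Euler's identity and Eq.~\ref{eq:coer},
\begin{align*}
x\cdot\nabla F_0/N&\ge3\av{x^2}+4r^4-hr,\\
x\cdot\nabla F_1/N&\ge5\av{x^2}+4r^4-4r^2/\alpha .
\end{align*}
Both right sides are at least $3\av{x^2}-C$, whereas $x\cdot\nabla\Ht/N\le\sqrt{\av{x^2}}$.
Hence $\av{x^2}\le C_1$.
The same bound holds at any critical point of $F_0$.
On the convex set $\Omega=\{\av{x^2}\le C_1,\ r\ge r_0\}$, the chain rule gives $\|\nabla F_j\|\le C\sqrt N$ and $\|\nabla^2F_j\|\le C$.

\emph{Step 2: $\theta$ is close to $0$ or $1$.}
If $0<\theta<1$, then $x\in\Omega$ and $|w|<\gamma$. Euler's identity gives
\begin{equation*}
x\cdot\nabla w=2w-2\eta-hr\le-\eta .
\end{equation*}
Evaluating Eq.~\ref{eq:hess} in the direction $x$ and using Eq.~\ref{eq:zmin}, we obtain $|\phi''(w/\gamma)|\le C\gamma$.
Now $|\phi''|$ is bounded away from zero on compact subsets of $(-1,1)$.
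So $\min\{\theta,1-\theta\}\le\omega(\gamma)$, for a function with $\omega(\gamma)\to0$ as $\gamma\to0$.

The last term of Eq.~\ref{eq:hess} is negative semidefinite.
Put $\zeta'=\zeta+C\omega(\gamma)$, which we can make as small as we wish.
Then either $\theta\le1/2$ and $x$ is a $\zeta'$-minimum of $F_0$, or $x\in\Omega$ and $x$ is a $\zeta'$-minimum of $F_1$.

\emph{Step 3: the first case is impossible.}
Since $\nabla^2F_0\succeq3I$, the function $F_0$ has a unique critical point $x^*$.
Writing $r_*$ for its scale, we have
\begin{equation*}
x^*=p\,(6I-A)^{-1}\one,\qquad p=(h-4r_*^3)/a .
\end{equation*}
Let $k=\one^T(6I-A)^{-1}\one/N\ge1/9$.
Averaging the coordinates gives $ar_*=pk$, that is,
\begin{equation*}
a^2r_*/k+4r_*^3=13a^3 .
\end{equation*}
Hence $r_*\ge a$.
Moreover $\av{(x^*)^2}\le p^2/9\le9a^2r_*^2$, so Eq.~\ref{eq:small} applies to $x^*/r_*$. Therefore
\begin{equation*}
w(x^*)\le r_*^2\Big({-\frac\alpha2}+13a^2\Big)+\eta\le-\frac{\alpha a^2}{4}+\eta=-\eta .
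\end{equation*}
In the first case, strong convexity gives $\|x-x^*\|\le\zeta'\sqrt N/3$.
For small $\zeta'$ this implies $x\in\Omega$ and $w(x)\le-\eta+C\zeta'\le-\eta/2$.
Then $\theta=1$, a contradiction.

\emph{Step 4: the second case gives a low energy.}
With $m=x/r$,
\begin{equation*}
F_1(x)/N=r^2D(m)+r^4+\eta .
\end{equation*}
Moving $x$ orthogonally to $\one$ leaves $r$ unchanged.
Hence $\nabla^2F_1(x)$ and $\nabla^2(ND)(m)$ agree as quadratic forms on $\one^\perp$.
If $\zeta'\le\zeta_1$, Lemma~\ref{lem:unstable} gives $q>1-\alpha$.

Rescaling $x$ leaves $m$ unchanged, so
\begin{equation*}
2r^2D(m)+4r^4=x\cdot\nabla F_1/N\le\zeta'\sqrt{C_1}.
\end{equation*}
Since $r\ge r_0$, this gives $D(m)\le\alpha$ for small $\zeta'$.
Finally $\sign x=\sign m$, and Lemma~\ref{lem:round} completes the proof.
\end{proof}

\subsection{One-dimensional Example}

A very good spreading rule can be written in closed form.
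Take the martingale of Bass~\cite{Bass} that ends at $\pm1$,
\begin{equation*}
M_\tau=\E[\sign B_1\,|\,B_\tau]=\erf\big(B_\tau/\sqrt{2(1-\tau)}\big),
\end{equation*}
and stop it at $\tau_*<1$. Its diffusion coefficient is
\begin{equation}
s(\tau,z)=\sqrt{\frac{2}{\pi(1-\tau)}}\;e^{-y^2},\qquad y=\erf^{-1}(z).
\end{equation}
This vanishes at $z=\pm1$, and $\partial_zs^2$ is a bounded multiple of $ye^{-y^2}$, so $s$ is a spreading rule.
Gaussian integration gives $\E s=\sqrt{2/\pi}$ and $\E s^2=2/(\pi\sqrt{1-\tau^2})$.
As $\tau_*\to1$, the variance $(2/\pi)\arcsin\tau_*$ tends to $1$, and the value tends to
\begin{equation}\label{eq:bass}
\frac2\pi\int_0^1\frac{d\tau}{(1-\tau^2)^{1/4}}
=\frac{\Gamma(3/4)}{\sqrt\pi\,\Gamma(5/4)}=0.7627\ldots
\end{equation}
This number is therefore attainable.
It exceeds $99.9\%$ of $P_*$, and its derivation uses nothing from the Parisi solution.

\section{Choosing the Parameters}

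The parameters are fixed in the following order, and none depends on $N$ or on the instance.
The accuracy $\varepsilon$ determines $\alpha$ and the spreading rule.
These determine $\kappa$, $\zeta_1$, and $L$ through Lemma~\ref{lem:unstable}.
Next come $a$, $h$, and $\eta$, through Eq.~\ref{eq:small}.
Last, $\gamma$ and $\zeta$ are taken small enough for Steps 3 and 4.

The stopping criterion is Eq.~\ref{eq:zmin}, and any optimizer that meets it may be used.
No alternation ratio or energy threshold has to be tuned.
Figure~\ref{fig:alg} gives one implementation.

\begin{figure}[htb]
\fbox{\parbox{0.93\linewidth}{\raggedright
\textbf{Input:} couplings $A$ and any $x\in[-1,1]^N$.\\[2pt]
\textbf{while} $x$ is not a $\zeta$-minimum of $\Ht$:\\
\quad\textbf{if} $\|\nabla\Ht(x)\|>\zeta\sqrt N$:\\
\qquad $x\leftarrow x-\nabla\Ht(x)/C_2$;\\
\quad\textbf{else}:\\
\qquad take a unit $y$ with $y^T\nabla^2\Ht\,y\le-\zeta/2$\\
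\qquad and $y\cdot\nabla\Ht\le0$;\\
\qquad $x\leftarrow x+\zeta y/(2C_2)$.\\[2pt]
\textbf{Output:} $\sign x$, optionally improved by local search on $H$.}}
\caption{\footnotesize One round of alternation with the Hamiltonian of Eqs.~\ref{eq:Ht} and~\ref{eq:R}.}
\label{fig:alg}
\end{figure}

To count its steps, note that $\Ht\le CN$ on $[-1,1]^N$.
By Eq.~\ref{eq:coer}, $\Ht/N\ge\av{x^2}-C$ everywhere.
A descent from the cube therefore stays in a ball $\av{x^2}\le C$.
On this ball, the Hessian of $\Ht$ has norm and Lipschitz constant at most some $C_2$ independent of $N$.
This follows from the chain rule, because $v$ and $\psi_\tau$ are constant and $b$ is quadratic outside a bounded interval.

By Taylor's theorem, a gradient step lowers $\Ht$ by at least $\zeta^2N/(2C_2)$, and a curvature step lowers it by at least $\zeta^3/(24C_2^2)$.
The loop thus ends after $O(N)$ steps.
The term $P$ is a sum over pairs of coordinates, so the gradient and Hessian require $O(N^2)$ evaluations of fixed smooth functions.
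As in Refs.~\cite{Montanari,Herman}, we count each such evaluation and each arithmetic operation as one unit.
An approximate diagonalization supplies $y$, so each step has polynomial cost.

\section{Applications}

\subsection{Sherrington-Kirkpatrick Model}

Two facts remain to be proved: the SK couplings are generic, and $P_*$ is attainable.
The first is a statement of free probability, which plays a similar role in Ref.~\cite{JSS}.

\begin{lemma}\label{lem:sk}
For each $L\ge1$ there is $c>0$ such that, for large $N$, the matrix $A$ of Eq.~\ref{eq:H} is $L$-generic with probability at least $1-e^{-cN}$.
\end{lemma}

\begin{proof}
The bound $\|A\|\le3$ fails with exponentially small probability~\cite{AGZ}.
Put $\rho=\sqrt{\av{s^2}}$.
If $(L+2)\rho^2\le1/L$, then Eq.~\ref{eq:generic} holds trivially, so we consider only the remaining pairs $(d,s)$.
Let $S=\diag(s)$, $W_{-1}=0$, $W_0=S$, and
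\begin{equation}\label{eq:rec}
W_{k+1}=\rho^{-1}S\big(AW_k-\rho^{-1}\av sW_{k-1}\big).
\end{equation}
Fix an integer $n\ge4L^3$ and set $W=n^{-1/2}\sum_{k=0}^{n-1}W_k$. Define
\begin{align*}
f&=N^{-1}\tr\big[W^T(\diag(d)-A)W\big],\\
f_0&=\av{ds^2}-2(1-1/n)\av s\rho .
\end{align*}

We first show that $f-f_0\to0$ in probability for any deterministic sequence $(d,s)$.
Passing to a subsequence, we may assume that the empirical law of $(d_i,s_i)$ converges to some $\nu$.
Then $A$ is asymptotically a semicircular element free from the diagonal matrices~\cite{AGZ}.
The limit has a standard realization on $\bigoplus_{k\ge1}L^2(\nu)^{\otimes k}$~\cite{Shl}.
Diagonal matrices multiply the first tensor factor.
The matrix $A$ acts as $\ell+\ell^*$, where $\ell\xi=1\otimes\xi$.
The normalized trace is the expectation in the vector $1\in L^2(\nu)$.

With averages now taken under $\nu$, let $\xi_k=\rho^{-k}s^{\otimes(k+1)}$ and $\xi_{-1}=0$.
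The vectors $\xi_k$, $k\ge0$, are orthogonal, have norm $\rho$, and satisfy
\begin{equation*}
S\ell\,\xi_k=\rho\,\xi_{k+1},\qquad \ell^*\xi_k=\rho^{-1}\av s\,\xi_{k-1}.
\end{equation*}
By Eq.~\ref{eq:rec} and induction, $W_k$ maps $1$ to $\xi_k$.
Between these vectors, the only nonzero matrix elements of $\diag(d)$ are the diagonal ones, which equal $\av{ds^2}$.
The only nonzero elements of $A$ join consecutive indices and equal $\av s\rho$.
Summing them gives $f_0$, as claimed.

We next make the convergence uniform.
On $\{\|A\|\le3\}$, the function $f$ is $(C/N)$-Lipschitz in the Gaussian variables $J_{ij}$.
Extend it to all $J$ with the same Lipschitz constant.
By the previous step, the median of the extension is $f_0+o(1)$, uniformly in $(d,s)$.
By Gaussian concentration, the extension differs from $f_0$ by more than $1/(8L)$ with probability at most $2e^{-cN^2}$.
On $\{\|A\|\le3\}$, both $f$ and $f_0$ are $C$-Lipschitz in $(d,s)$ for the supremum norm.
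A union bound over a net of $e^{O(N)}$ pairs gives $|f-f_0|\le1/(4L)$ for all $(d,s)$ at once.

Finally, suppose that $\diag(d)+X\succeq A$. Then
\begin{equation*}
0\le f+N^{-1}\tr(W^TXW)\le f+\|W\|^2L/\sqrt N .
\end{equation*}
Since $\|W\|$ is bounded, $f_0\ge-1/(2L)$ for large $N$.
Since $2\av s\rho/n\le1/(2L)$, Eq.~\ref{eq:generic} follows.
\end{proof}

For the second fact we use the martingale and energy computation of Montanari~\cite{Montanari}, repeated here in our notation.
Let $\beta>1$, let $\mu$ be the Parisi measure at inverse temperature $\beta$, and write $\mu_t=\mu([0,t])$.
Let $\Phi(t,y)$ and $Y_t$ solve
\begin{gather*}
\partial_t\Phi+\tfrac{\beta^2}{2}(\Phi_{yy}+\mu_t\Phi_y^2)=0,\quad\Phi(1,y)=\log\cosh y,\\
dY_t=\beta^2\mu_t\Phi_y(t,Y_t)\,dt+\beta\,dB_t,\quad Y_0=0 .
\end{gather*}
We need the following known results.
\begin{enumerate}
\item[(i)] The $y$-derivatives of $\Phi$ of positive order are bounded and jointly continuous, $\Phi_{yy}>0$, and $\Phi_y(t,\cdot)$ is odd with range $(-1,1)$. The process $M_t=\Phi_y(t,Y_t)$ obeys $dM_t=\beta\Phi_{yy}\,dB_t$, and $\E M_t^2=t$ on the support of $\mu$~\cite{AC,Lopatto}.
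\item[(ii)] The support of $\mu$ is an interval $[0,q_\beta]$ (Theorem~1.1 of Ref.~\cite{Lopatto}).
\item[(iii)] The convex function $F(\beta)=\lim N^{-1}\E\log\sum_\sigma e^{-\beta H(\sigma)}$ has derivative $\beta\int_0^1t\mu_t\,dt$~\cite{Panchenko}.
\end{enumerate}

\begin{lemma}\label{lem:parisi}
The Parisi value $P_*$ is attainable.
\end{lemma}

\begin{proof}
For $t\le q_\beta$, define $s(t,\Phi_y(t,y))=\beta\Phi_{yy}(t,y)$.
Then $\partial_zs^2=2\beta^2\Phi_{yyy}$ is bounded.
Since $\Phi_{yy}$ is integrable in $y$, the limits of $s$ at $z=\pm1$ are zero.
So $s$ is a spreading rule with variance $q_\beta$, and (i) and (ii) give $\E s^2=1$.

Let $u(t)=\E s(t,M_t)\le1$.
It\^o's formula gives $u'=-\beta\mu_t\,\E s^2=-\beta\mu_t$ almost everywhere.
At $t=q_\beta$ we have $\Phi_y=\tanh y$, so $u(q_\beta)=\beta(1-q_\beta)$.
In particular, $1-q_\beta\le1/\beta$.
Integrating by parts and using (iii), we find that the value is
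\begin{equation*}
\int_0^{q_\beta}u\,dt=F'(\beta)-\frac\beta2(1-q_\beta)^2\ge F'(\beta)-\frac1{2\beta}.
\end{equation*}
Finally, $F(0)=\log2$ and $F(\beta)\ge\beta P_*$, so convexity gives $F'(\beta)\ge P_*-(\log2)/\beta$.
Now let $\beta\to\infty$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:det}, Lemmas~\ref{lem:sk} and~\ref{lem:parisi}, and the step count of the previous section.

\subsection{Limitations}

The theorem concerns the energy per spin and does not locate the exact ground state.
Our algorithm is also slower than message passing~\cite{Herman}.
What we gain is a guarantee that holds for every initial point and every local optimizer.
We have not estimated how the constants depend on $\varepsilon$, and we expect the dependence to be poor.
We make no claim about performance at the sizes simulated in Ref.~\cite{AMM}.

The alternate Hamiltonian acts on real-valued spins, and its instabilities involve many coordinates at once.
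A search that tests one coordinate at a time may stop at a saddle point.
Finally, result (ii) comes from a recent preprint.
It is used only in Lemma~\ref{lem:parisi}; without it, Theorem~\ref{thm:main} holds with the constant of Eq.~\ref{eq:bass} in place of $P_*$.

\section{Discussion}

The poor local minima of the SK model can all be removed by adding one function that knows nothing about the instance.
That function must depend on more than the energy, but the empirical distribution of the coordinates is enough.
The resulting static landscape performs two tasks that are usually left to a metaheuristic.
The rescaled norm $q$ serves as an annealing schedule, and the contraction of the scale $r$ serves as a restart.

It remains open whether a sum of identical one-site potentials can have the same property, or whether a coupling between sites such as Eq.~\ref{eq:R} is necessary.
It is also natural to ask about mixed $p$-spin models, where message passing stops at a threshold that can lie above the ground state energy~\cite{AMS}.
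The forecast $D$ has an evident analogue there, but our use of homogeneity would have to be replaced.

\end{document}
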